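\documentclass[pre,aps,onecolumn]{revtex4-1}
\usepackage{amsmath,amssymb}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\re{\mathop{\rm Re}}
\def\im{\mathop{\rm Im}}
\newcommand{\claim}[2]{\medskip\noindent{\bf #1.} {\it #2}\medskip}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{center}
{\Large{\bf Directed Animals and the Zeros at the Yang-Lee Edge}} \\[1cm]
\underbar{Abstract}
\end{center}

The relation $\theta(d)=\sigma(d-1)+1$ between directed animals and the
Yang-Lee edge presupposes that the zeros of a hard-core lattice gas form a
line near its negative-activity singularity. It is proved that on every
periodic lattice these zeros are confined to a cusp tangent to the real
axis. The bound on the width of the cusp has the optimal order on the Bethe
lattice. The animal numbers are then expressed, with a controlled error, as
the Laplace transform of the distribution of zeros. This establishes the
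exponent relation in all dimensions, with the corresponding relation between
amplitudes, and leads to the bounds $(d-1)/d\le\theta(d)\le 3/2$. The cusp
theorem and the exponent relation are extended to hard spheres, and hence to
continuum branched polymers.

\section{Directed Animals and Hard-Core Gases}

Directed animals were connected to the Yang-Lee edge in the early eighties,
by Cardy using field theory \cite{cardy}, and by Dhar using an exact mapping
to a lattice gas \cite{dhar83}. In Dhar's lectures \cite{dhar17} the argument
has two steps. The first identifies the generating function of
$d$-dimensional animals with the density of a $(d-1)$-dimensional hard-core
gas at negative activity, and is exact. The second takes the zeros of this
gas to lie on a line ending at the singularity, and reads off the animal
exponent from their density. This step is heuristic, as the Lee-Yang circle
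theorem does not apply to repulsive gases. Here we prove a local substitute
for that theorem, which is strong enough to complete the argument. Background
on the negative-activity singularity may be found in \cite{laifisher,review}.

\subsection{The Models}

Let $G$ be an infinite connected graph of bounded degree, with finitely many
inequivalent sites under its automorphisms. For a finite set of sites
$\Lambda$, the partition function of the nearest-neighbour exclusion gas at
activity $-x$, with free boundary conditions, is
\be
Z_\Lambda(x)=\sum_{I\subset\Lambda,\ I\ {\rm independent}}(-x)^{|I|}.
\ee
The edge $x_c$ is the infimum of the positive zeros of all the $Z_\Lambda$.
It is positive \cite{shearer}, and a path of three sites shows that
$x_c<1/2$. We use the standard sign property of the Mayer series
\cite{scottsokal}: if each site has its own variable $x_v$, then
$-\log Z_\Lambda$ has nonnegative Taylor coefficients. Only monomials with
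connected support occur, and the coefficient of a monomial is the same for
all $\Lambda$ containing its support. By Pringsheim's theorem the series
converges for $|x|<x_c$.

For $v\in\Lambda$, let $\bar v$ be the set consisting of $v$ and its
neighbours, and put
\be
R_{\Lambda,v}=\frac{xZ_{\Lambda-\bar v}}{Z_{\Lambda-v}},\qquad
Y_{\Lambda,v}=\frac{Z_{\Lambda-v}}{Z_\Lambda}=\frac1{1-R_{\Lambda,v}}.
\ee
The series $\log Y_{\Lambda,v}$ and $\log(R_{\Lambda,v}/x)$ have nonnegative
coefficients, which increase with $\Lambda$. Let $R_v$ and
$\rho_v=R_v/(1-R_v)$ be the infinite-volume limits of $R_{\Lambda,v}$ and
$Y_{\Lambda,v}-1$. Thus $-\rho_v$ is the density at $v$. It may diverge as
$x\uparrow x_c$, but $R_v(x_c)\le1$. Define
\be
\omega(t)=\max_v\ \log\frac{R_v(x_c)}{R_v(x_ce^{-t})},\qquad t\ge0.
\ee
Each of the finitely many functions in this maximum has the form
$t+\sum_nc_n(1-e^{-nt})$, with $c_n\ge0$ and $\sum_nc_n<\infty$. Hence
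$\omega$ is increasing, and
\be
\omega(t)\to0\ \ \hbox{as }t\to0,\qquad \omega(t)\ge t,\qquad
\omega(at)\le(1+a)\,\omega(t). \label{omega}
\ee

When discussing animals, we take $G$ to be a translation-invariant graph on
$\mathbb Z^{d-1}$, with $d\ge2$, and drop the index $v$. Choose a proper
colouring $c$ of $G$ by the integers modulo $q$. The directed lattice has
sites $(v,k)$ with $k\equiv c(v)$ modulo $q$. There is a bond from $(v,k)$
to $(v',k')$ when $v,v'$ are neighbours and $0<k'-k<q$. The chain gives the
directed square lattice, the square lattice gives the body-centred cubic
lattice, and the triangular lattice gives the simple cubic lattice with first
and second neighbour bonds. Let $A_n$ count the sets of $n$ sites, containing
a fixed root, in which every site can be reached from the root by a directed
path within the set. Dhar's mapping \cite{dhar83,dhar17,leborgne} states that
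\be
\sum_{n\ge1}A_ny^n=\rho(x),\qquad x=\frac y{1+y}. \label{map}
\ee
We write $\lambda=1/x_c-1$ and $\kappa=1/[x_c(1-x_c)]$.

\subsection{Relation to the Yang-Lee Edge}

All zeros of $Z_\Lambda$ are real if $G$ is a line graph \cite{heilmann}, or
more generally if it is claw-free \cite{chudnovsky}. This excludes the
triangular lattice, and the hypercubic lattices other than the chain. For
hard squares and hard hexagons, the numerical work of Assis et al
\cite{assis} shows a real segment of zeros ending at the edge, together with
a positive fraction of non-real zeros elsewhere.

The zero-free regions of \cite{shearer,peters,bencs} hold for all graphs of a
given maximum degree. They therefore stop at the edge of the Bethe lattice,
which for degree four is $27/256\simeq0.105$, whereas hard squares have
$x_c\simeq0.119$. For a given finite connected graph, the zero of smallest
modulus is unique \cite{goldwurm}, and Prakash and Sharma \cite{prakash} have
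bounded its separation from the others. That separation is not uniform in
the volume. Our main result holds at the true edge of the lattice, for all
volumes at once.

\claim{Theorem 1}{Write a zero of any $Z_\Lambda$ as $x_ce^{s}$, with
$|\im s|\le\pi$. Then $\re s\ge0$, and
\be
|\im s|\le 2400\,|s|\,\omega(|s|). \label{cusp}
\ee}

As $\omega$ vanishes at the origin, the zeros can approach $x_c$ only
tangentially to the real half-line $x>x_c$.

Now take a sequence of growing cubes $\Lambda\subset\mathbb Z^{d-1}$, and
give mass $1/|\Lambda|$ to each zero $\zeta$ of $Z_\Lambda$. Let $\nu$ be any
subsequential weak limit of these measures on the Riemann sphere. Put
\be
N(r)=\nu\{|\zeta-x_c|\le r\},\qquad
\Phi(u)=\int_{[0,\infty)} e^{-ur}\,dN(r).
\ee
A line density of zeros proportional to $r^\sigma$ corresponds to
$N(r)\propto r^{\sigma+1}$.

\claim{Theorem 2}{For some $c>0$, as $n\to\infty$,
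\be
(1-x_c)\lambda^{-n}A_n=\Phi(\kappa n)
+O\big(\omega(1/n)\,\Phi(\kappa n/4)\big)+O(e^{-cn}). \label{laplace}
\ee
For each $\theta>0$, we have $N(r)=O(r^\theta)$ as $r\to0$ if and only if
$A_n=O(\lambda^nn^{-\theta})$. Further, if $S$ is a positive slowly varying
function and $k>\theta-1$ is an integer, the following are equivalent:
\begin{enumerate}
\item[(a)] $N(r)\sim r^\theta S(1/r)$ as $r\to0$;
\item[(b)] $(1-x_c)\lambda^{-n}A_n\sim\Gamma(\theta+1)\,(\kappa n)^{-\theta}S(n)$
as $n\to\infty$;
\item[(c)] $\rho^{(k)}(x_c-\epsilon)\sim
x_c\,\Gamma(\theta+1)\Gamma(k+1-\theta)\,\epsilon^{\theta-k-1}S(1/\epsilon)$
as $\epsilon\downarrow0$.
\end{enumerate}
When they hold, $A_{n+1}/A_n=\lambda\,[1-\theta/n+o(1/n)]$.}

Here $\sim$ means that the ratio tends to one. Define $\theta(d)$ as the
supremum of the $\theta$ with $A_n=O(\lambda^nn^{-\theta})$, and
$\sigma(d-1)$ as the supremum of the $\sigma$ with $N(r)=O(r^{\sigma+1})$,
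both for the given lattice. Then
\be
\theta(d)=\sigma(d-1)+1 \label{relation}
\ee
holds with no scaling hypothesis, and for every choice of $\nu$. Both
exponents are finite, by the next result.

\claim{Theorem 3}{There is a constant $C$ with
$A_n\le C\lambda^nn^{-(d-1)/d}$ for all $n$, and $\theta(d)\le3/2$. Hence
$-1/d\le\sigma(d-1)\le1/2$.}

The first bound is attained for $d=2$. It is the counterpart of the bound of
Madras for undirected animals \cite{madras}, which was obtained by a
different, geometrical argument.

\section{Location of the Zeros}

Zero-free regions are commonly found by showing that a recursion for ratios
of partition functions preserves some fixed set \cite{peters,bencs}. We use
the same recursion, but measure each ratio relative to its own value at
$x_c$. Its complex displacement is compared with its real displacement at an
activity slightly below the edge. None of these values needs to be known.

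\subsection{The Recursion Relation}

Call $(\Lambda,v)$ a boundary pair if $v\in\Lambda$ has a neighbour outside
$\Lambda$. Every finite nonempty $\Lambda$ contains such a $v$. Let
$v_1,\dots,v_m$ be the neighbours of $v$ in $\Lambda$, in any order, and let
$\Lambda_i=\Lambda-\{v,v_1,\dots,v_{i-1}\}$. Telescoping gives the well-known
identity \cite{scottsokal}
\be
R_{\Lambda,v}=x\prod_{i=1}^mY_{\Lambda_i,v_i}, \label{rec}
\ee
in which every $(\Lambda_i,v_i)$ is a boundary pair.

If $v'\notin\Lambda$ is a neighbour of $v$, then $Y_{\Lambda,v}$ can be taken
as the first factor in (\ref{rec}) for $R_{\Lambda+v',v'}$. For $0<x<x_c$,
the latter is less than 1, while all the factors $Y$ are increasing and at
least 1. So $Y_{\Lambda,v}\le1/x$ for a boundary pair. Removing sites one at
a time gives $Z_\Lambda(x_c)\ge x_c^{|\Lambda|}>0$. Using also the
monotonicity of the coefficients in $\Lambda$, we get, for every boundary
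pair and $x_1=x_ce^{-\tau}$ with $\tau\ge0$,
\be
Y(x_c)\le\frac1{x_c},\qquad
\log\frac{R(x_c)}{R(x_1)}\le\omega(\tau),\qquad
\log\frac{Y(x_c)}{Y(x_1)}\le\omega(\tau). \label{small}
\ee

Introduce the two functions
\be
E(z)=1-e^{-z},\qquad L(z)=\log(1+z).
\ee
Let $x=x_ce^{-t}$, and suppose that the factors in (\ref{rec}) are written as
$Y_i(x)=Y_i(x_c)e^{-z_i}$. With $a=R(x_c)/[1-R(x_c)]>0$, we have
\be
\frac{1-R(x)}{1-R(x_c)}=1+aE\Big(t+\sum_iz_i\Big). \label{step1}
\ee
If $aE(t+\sum_i z_i)$ is not a negative real number, this is nonzero, and
$Y(x)=Y(x_c)e^{-z}$ with
\be
z=L\Big(aE\Big(t+\sum_iz_i\Big)\Big). \label{step2}
\ee
The recursion thus involves only $E$, $L$ and linear combinations with
positive coefficients.

\subsection{An Invariant Cone}

Fix $0<\delta\le\pi/4$. For $z=|z|e^{i\phi}$ in the sector
$0\le\phi<\pi-\delta$, define
\be
\ell(z)=\frac{|z|\,e^{\phi}\sin\delta}{60\,\sin(\phi+\delta)},\qquad
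\ell(0)=0.
\ee
Let ${\cal K}$ be the set of pairs $(z,u)$ with $z$ in this sector or zero,
and $u\ge\ell(z)$. A function $|z|f(\phi)$ is convex if $f+f''\ge0$. Here
$(\log f)''=1/\sin^2(\phi+\delta)>0$, so $\ell$ is convex. Also $f$ is
bounded away from zero, and diverges as $\phi\to\pi-\delta$. Therefore
${\cal K}$ is a closed convex cone.

\claim{Lemma 1}{Let $M$ be either $E$ or $L$. If $(z,u)\in{\cal K}$ and
$u\le(\sin\delta)/600$, then $(M(z),M(u))\in{\cal K}$.}

To prove this we use the reciprocal coordinate, in which both maps are nearly
translations, as is usual near a parabolic fixed point \cite{milnor}. The
factor $e^\phi$ in $\ell$ absorbs the deviation from a translation. In both
cases
\be
\frac1{M(z)}=\frac1z+\frac12+\psi(z),\qquad \psi(0)=0.
\ee
The Taylor coefficients of $\psi$ are the numbers $B_j/j!$ for $E$, and the
Gregory coefficients for $L$, of index $j\ge2$. They are real, and at most
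$1/12$ in modulus. For $|z|\le1/10$ we therefore have $|\psi'|\le1/4$, and so
$|\psi|\le1/40$ and $|\im\psi|\le|\im z|/4$.

We may assume $z\ne0$. Put $w=1/\bar z$ and $\eta=\im z\ge0$. Then $w$ has
argument $\phi$, and
\be
\frac1{\ell(z)}=60\,e^{-\phi}h(w),\qquad
h(w)=\re w+\cot\delta\,\im w=\frac{\sin(\phi+\delta)}{|z|\sin\delta}.
\ee
The hypothesis gives $h(w)\ge10/\sin\delta$, which implies $|z|\le1/10$. The
point $w'=1/\overline{M(z)}$ equals $w+g$, where
\be
0.475\le\re g\le|g|\le0.525,\qquad|\im g|\le\eta/4.
\ee

Consider first its argument $\phi'$, which is that of $M(z)$. As
$\im w=\eta/|z|^2$, we have $\im w'\ge0$. Also $w'/w=1+g\bar z$, with
$|g\bar z|\le0.06$ and $\im(g\bar z)\le-0.475\,\eta+\eta/40=-0.45\,\eta$.
Hence
\be
0\le\phi'\le\phi-\eta/3,
\ee
and $M(z)$ lies in the sector. Next, as $h$ is linear,
\be
h(w')\ge h(w)+0.475-\frac\eta4\cot\delta
\ge\Big(1-\frac\eta{40}\Big)h(w)+0.475.
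\ee
Now $e^{\eta/3}(1-\eta/40)\ge1$ and $60\times0.475\,e^{-\pi}>1$. The last two
displays therefore give
\be
\frac1{\ell(M(z))}\ge\frac1{\ell(z)}+1\ge\frac1u+1.
\ee
Both $E(u)$ and $L(u)$ are at least $u/(1+u)$. So $\ell(M(z))\le M(u)$, and
the lemma is proved.

\subsection{Zeros near the Edge}

We now prove Theorem 1. There are no zeros in $|x|<x_c$, so $\re s\ge0$.
Suppose that $s$ violates (\ref{cusp}). By complex conjugation we may take
$\im s<0$. Write $t=-s=\tau e^{i(\pi-2\delta)}$, with $0<\delta\le\pi/4$.
Since $|\im s|/|s|=\sin2\delta\le2\sin\delta$, we have
\be
\omega(\tau)<\frac{\sin\delta}{1200}. \label{hyp}
\ee
Also $\ell(t)=\tau e^{\pi-2\delta}/60\le\tau$, so that
$(t,\tau)\in{\cal K}$.

Let $x=x_ce^{-t}$ and $x_1=x_ce^{-\tau}$. We show by induction on $|\Lambda|$
that $Z_\Lambda(x)\ne0$, and that for each boundary pair
\be
Y(x)=Y(x_c)e^{-z},\qquad Y(x_1)=Y(x_c)e^{-u},\qquad
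\hbox{with }(z,u)\in{\cal K}. \label{ind}
\ee
The empty set is trivial. Assume the claim for smaller sets, and let
$(z_i,u_i)$ belong to the factors in (\ref{rec}). The pair
$(t+\sum z_i,\ \tau+\sum u_i)$ is in ${\cal K}$. Its second component is
$\log[R(x_c)/R(x_1)]$, which is at most $\omega(\tau)$ by (\ref{small}). By
(\ref{hyp}) and Lemma 1,
\be
\Big(aE\big(t+\textstyle\sum z_i\big),\
aE\big(\tau+\textstyle\sum u_i\big)\Big)\in{\cal K}.
\ee
The first component is then not a negative real number, so
$Z_\Lambda(x)=Z_{\Lambda-v}(x)[1-R(x)]\ne0$. By (\ref{step1}) and
(\ref{small}), the second component is
\be
\frac{Y(x_c)}{Y(x_1)}-1\le e^{\omega(\tau)}-1\le2\omega(\tau).
\ee
Lemma 1 applies again, now with $L$, and (\ref{step2}) gives (\ref{ind}).
Thus $x_ce^s$ is not a zero of any $Z_\Lambda$, which proves the theorem.

\subsection{The Bethe Lattice}

The order of the bound (\ref{cusp}) cannot be improved in general. On the
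Bethe lattice with branching number $b\ge2$, the ratio $R'$ at the root of a
branch solves $R'(1-R')^b=x$, and $R=R'/(1-R')$. There is a square-root
singularity at $x_c=b^b/(b+1)^{b+1}$, so $\omega(t)$ is of order $\sqrt t$.
Theorem 1 then gives $\im s=O(|s|^{3/2})$.

On the other hand, the zeros for finite subtrees accumulate at every point of
the curve $x=\alpha b^b/(b+\alpha)^{b+1}$, $|\alpha|=1$ \cite{peters}.
Setting $\alpha=e^{i\beta}$, we find on this curve
\be
s=\frac{b}{2(b+1)}\,\beta^2+i\,\frac{b(b-1)}{6(b+1)^2}\,\beta^3+O(\beta^4).
\ee
So the order $|s|^{3/2}$ is attained. In particular, the theorem cannot be
strengthened to say that the zeros near the edge are exactly real.

\subsection{Zeros away from the Edge}

To study $A_n$ we must also exclude other singularities on the circle of
convergence in the variable $y=x/(1-x)$. Its radius is $y_c=1/\lambda<1$.

\claim{Lemma 2}{For every $r>0$ there is a $c>0$ such that each zero $\zeta$
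of each $Z_\Lambda$ with $|\zeta-x_c|\ge r$ satisfies
$|1/\zeta-1|\le(1-c)\lambda$.}

For a boundary pair put $B=Y-1$ and $P=\prod_{i=1}^m(1+B_i)$. Then
(\ref{rec}) becomes
\be
\frac{Z_\Lambda}{Z_{\Lambda-v}}=\frac{1-y(P-1)}{1+y},\qquad
B=\frac{yP}{1-y(P-1)}.
\ee
If $m=0$ then $B=y$, and we set $X=0$. If $m\ge1$ we write $B=y+y^2+X$. In
the latter case $X=\Psi(y,X_1,\dots,X_m)$, where $\Psi$ is one of finitely
many rational functions. As $P$ dominates $1+y$ term by term, $B$ dominates
$y/(1-y)$. So $\Psi$ has nonnegative Taylor coefficients, and those of $y^3$
and $y^4$ are at least 1.

Let $X^c\ge0$ be the value of $X$ at $y_c$. By (\ref{small}) these values are
uniformly bounded, and the denominator $1-y(P-1)$ is at least $x_c$ at $y_c$.
There are thus constants $K>0$ and $0<\epsilon_0<1-y_c$, depending only on
$G$, with the following property. If $y_c$ is replaced by $y_c+\epsilon$,
where $0\le\epsilon\le\epsilon_0$, and the $X_i$ are kept at $X_i^c$, then
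the denominator stays positive and $\Psi$ grows by at most $K\epsilon$.

Put $\gamma(y)=|y|^3+|y|^4-|y^3+y^4|$, and suppose that
\be
|y|\le y_c+\epsilon,\qquad\epsilon=\min\{\epsilon_0,\gamma(y)/K\}.
\label{region}
\ee
If $|X_i|\le X_i^c$ for all $i$, then $|y(P-1)|<1$. For $m\ge1$, grouping the
terms $y^3+y^4$ before taking absolute values gives
\be
|X|\le\Psi(|y|,X_1^c,\dots,X_m^c)-\gamma(y)\le X^c+K\epsilon-\gamma(y)\le X^c.
\ee
By induction, no $Z_\Lambda$ vanishes in the region (\ref{region}). This
region contains the disc $|y|\le y_c$, and a neighbourhood of each of its
boundary points other than $y_c$. As $1/\zeta-1$ is the value of $1/y$ at
$x=\zeta$, the lemma follows by compactness.

\section{Animal Numbers and the Density of Zeros}

\subsection{The Laplace Transform Formula}

In a finite cube,
$\sum_v(Y_{\Lambda,v}-1)=-xZ'_\Lambda/Z_\Lambda=\sum_\zeta x/(\zeta-x)$. The
coefficient of $x^n$ in $Y_{\Lambda,v}-1$ lies between zero and that in
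$\rho$. It equals the latter when $v$ is more than $n$ steps from the
boundary. Dividing by $|\Lambda|$, passing to the limit and using
(\ref{map}), we get
\be
\rho(x)=\int\frac{x}{\zeta-x}\,d\nu(\zeta),\qquad
A_n=\int\frac1\zeta\Big(\frac1\zeta-1\Big)^{n-1}d\nu(\zeta). \label{rep}
\ee
The measure $\nu$ has mass at most one, and its support obeys Theorem 1 and
Lemma 2. Hence, for every $\delta>0$ there is an $\epsilon>0$ such that the
animal generating function is analytic for $|y|<y_c+\epsilon$, $y\ne y_c$,
$|\arg(y-y_c)|>\delta$. This is the ``$\Delta$-analyticity'' required in
singularity analysis \cite{flajolet}, now available in every dimension.

Let $\zeta$ be in the support of $\nu$, with $r=|\zeta-x_c|\le r_0$ and $r_0$
small. Theorem 1 and (\ref{omega}) give
\be
\zeta-x_c=r\,[1+O(\omega(r))],\qquad
\frac{1/\zeta-1}{\lambda}=\exp\big(-\kappa r\,[1+O(\omega(r))]\big).
\label{near}
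\ee
By (\ref{rep}), the integrand for $(1-x_c)\lambda^{-n}A_n$ is the $n$-th
power of the last expression, multiplied by $(1-x_c)/(1-\zeta)=1+O(r)$. It
differs from $e^{-\kappa nr}$ by at most
\be
C\,[r+nr\,\omega(r)]\,e^{-\kappa nr/2}\le
C'\,\omega(1/n)\,e^{-\kappa nr/4},
\ee
where we used $r\le\omega(r)\le(1+nr)\,\omega(1/n)$. The range $r>r_0$
contributes $O(e^{-cn})$ to $\lambda^{-n}A_n$ by Lemma 2, and likewise to
$\Phi(\kappa n)$. This proves (\ref{laplace}).

\subsection{Relation between the Exponents}

There is a similar formula on the real axis. Let
\be
T_k(\epsilon)=k!\int\frac{dN(r)}{(r+\epsilon)^{k+1}}
=\int_0^\infty u^ke^{-\epsilon u}\Phi(u)\,du.
\ee
The $k$-th derivative of $x/(\zeta-x)$ is $k!\,\zeta/(\zeta-x)^{k+1}$, apart
from an additive constant when $k=0$. For $x=x_c-\epsilon$ and $r\le r_0$,
equation (\ref{near}) gives $\zeta-x=(r+\epsilon)[1+O(\omega(r_0))]$. The
contribution of $r>r_0$ stays bounded as $\epsilon\to0$. Hence
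\be
\rho^{(k)}(x_c-\epsilon)=x_cT_k(\epsilon)\,[1+O(\omega(r_0))]+O(1),
\label{stieltjes}
\ee
where only the constant in the last term depends on $r_0$. As $r_0$ can be
arbitrarily small, $\rho^{(k)}\sim x_cT_k$ whenever either side diverges.

We can now complete the proof of Theorem 2. If $N(r)=O(r^\theta)$, then
$\Phi(u)=O(u^{-\theta})$, and (\ref{laplace}) gives
$A_n=O(\lambda^nn^{-\theta})$. Conversely, this bound and (\ref{map}) give
$\rho^{(k)}(x_c-\epsilon)=O(\epsilon^{\theta-k-1})$ for $k>\theta-1$. Then
$N(\epsilon)=O(\epsilon^\theta)$ follows from (\ref{stieltjes}) and
\be
N(\epsilon)\le(2\epsilon)^{k+1}T_k(\epsilon). \label{cheb}
\ee

For the asymptotic statements we use Karamata's theorem \cite{bgt}. It says
that a nondecreasing function $U$, vanishing on the negative axis, satisfies
$U(r)\sim r^\alpha S(1/r)$ as $r\to0$ if and only if
$\int e^{-ur}dU(r)\sim\Gamma(\alpha+1)u^{-\alpha}S(u)$ as $u\to\infty$. The
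same holds with the roles of $0$ and $\infty$ exchanged. Thus (a) is
equivalent to
\be
\Phi(u)\sim\Gamma(\theta+1)\,u^{-\theta}S(u). \label{phi}
\ee
If this holds, both error terms in (\ref{laplace}) are negligible, and we
obtain (b).

Assume (b), and let $C_0=\Gamma(\theta+1)\kappa^{-\theta}/(1-x_c)$. As
$y\uparrow y_c$, the $k$-th derivative of $\sum A_ny^n$ is asymptotic to
\be
C_0\,\lambda^k\,\Gamma(k+1-\theta)\,(1-\lambda y)^{\theta-k-1}\,
S\big(1/(1-\lambda y)\big),
\ee
and the lower derivatives are of smaller order. At $x_c$ we have
$\lambda\,dy/dx=\kappa$, so $1-\lambda y\sim\kappa\epsilon$. The chain rule
gives (c), because $C_0\kappa^{\theta-1}=x_c\Gamma(\theta+1)$.

Assume (c). Then (\ref{stieltjes}) determines the asymptotics of $T_k$, and
Karamata's theorem gives
\be
\int_0^Uu^k\Phi(u)\,du\sim
\frac{\Gamma(\theta+1)}{k+1-\theta}\,U^{k+1-\theta}S(U).
\ee
As $\Phi$ is monotone, comparing the integrals up to $U$ and $(1\pm h)U$, and
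then letting $h\to0$, gives (\ref{phi}). This is (a).

Finally, $\lambda^{-n}A_n-\lambda^{-n-1}A_{n+1}$ is the integral for
$\lambda^{-n}A_n$ with an extra factor, which near the edge is
$\kappa r[1+O(\omega(r))]$. The estimate used for (\ref{laplace}) shows that
this difference, multiplied by $1-x_c$, is
\be
-\kappa\Phi'(\kappa n)+O\big(n^{-1}\omega(1/n)\Phi(\kappa n/4)\big)
+O(e^{-cn}).
\ee
Since $\Phi'$ is monotone, (\ref{phi}) implies $-u\Phi'(u)\sim\theta\Phi(u)$.
The formula for $A_{n+1}/A_n$ follows, and Theorem 2 is proved.

\subsection{Bounds on the Exponents}

The first part of Theorem 3 comes from a correlation inequality. Give each
site its own variable, let $D_v=x_v\,\partial/\partial x_v$, and put
$\chi(u,w)=-D_uD_w\log Z_\Lambda$. We evaluate it with all variables equal to
$x\in(0,x_c)$. The series $R=R_{\Lambda,v}$ has nonnegative coefficients, and
\be
-\log Z_\Lambda=-\log Z_{\Lambda-v}-\log(1-R),\qquad D_vR=R.
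\ee
Hence $\chi(u,v)=D_uR/(1-R)^2$. Dropping nonnegative terms, we also get
\be
\chi(u,w)\ge\frac{D_uR\;D_wR}{(1-R)^2}=(1-R)^2\,\chi(u,v)\,\chi(v,w).
\ee
If $u,v$ are neighbours, then $D_uD_vZ_\Lambda=0$, and so
$\chi(u,v)=(Y_{\Lambda,u}-1)(Y_{\Lambda,v}-1)$.

Pass to infinite volume, where $(1-R)\rho=R$, and iterate along a shortest
path. For $w$ at graph distance $j\ge1$ from the origin, this gives
$\chi(0,w)\ge\rho^2R^{2(j-1)}$. Now $R=\rho/(1+\rho)\ge e^{-1/\rho}$. If
$\rho\ge1$, there are at least $c\rho^{d-1}$ sites with $1\le j\le\rho$, and
therefore
\be
x\rho'(x)=\sum_w\chi(0,w)\ge c\,e^{-2}\rho^{\,d+1}.
\ee
Integrating up to $x_c$ gives $\rho(x_c-\epsilon)=O(\epsilon^{-1/d})$, which
holds trivially if $\rho$ never reaches 1. By (\ref{stieltjes}) and
(\ref{cheb}) with $k=0$, we get $N(r)=O(r^{(d-1)/d})$. Theorem 2 turns this
into the stated bound on every $A_n$.

For the second part we show that $\omega(\tau)\ge c\sqrt\tau$ for small
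$\tau$. Let $x_1=x_ce^{-\tau}$ and $x_c\le x\le x_ce^{\tau/2}$. Suppose that
a boundary pair satisfies
\be
0<R(x)R(x_1)\le R(x_c)^2. \label{mf}
\ee
Put $u=\log[R(x_c)/R(x_1)]\le\omega(\tau)$, and recall that
$a=Y(x_c)-1\le1/x_c$. For small $\tau$, and a constant $K$ depending only on
$G$,
\be
\frac{[1-R(x)][1-R(x_1)]}{[1-R(x_c)]^2}\ge1-a(1+a)(e^u+e^{-u}-2)
\ge e^{-K\omega(\tau)^2}.
\ee
Thus $0<Y(x)Y(x_1)\le Y(x_c)^2e^{K\omega(\tau)^2}$. Let $\Delta$ be the
degree of $G$. If $\Delta K\omega(\tau)^2\le\tau/2$, then (\ref{rec})
propagates (\ref{mf}) to all boundary pairs by induction. No $Z_\Lambda$
would then vanish on $[0,x_ce^{\tau/2}]$, contrary to the definition of
$x_c$. This proves the lower bound on $\omega$.

If we had $A_n=O(\lambda^nn^{-\theta})$ with $3/2<\theta<2$, then $\rho(x_c)$
would be finite, with
$\rho(x_c)-\rho(x_c-\epsilon)=O(\epsilon^{\theta-1})$. This would give
$\omega(\tau)=o(\sqrt\tau)$, a contradiction. Theorem 3 is proved.

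\subsection{Two and Three Dimensions}

The amplitude in (b) can be checked for $d=2$. The zeros for a chain of $m$
sites are $1/[4\cos^2(\pi j/(m+2))]$, with $1\le j\le(m+1)/2$. So $x_c=1/4$,
$\kappa=16/3$ and $N(r)\sim2\sqrt r/\pi$. Then (b) reads
$A_n\sim3^n/\sqrt{3\pi n}$, the known result for the square lattice
\cite{dhar83}.

For hard hexagons, Baxter's solution \cite{baxter} gives a density diverging
as a constant times $\epsilon^{-1/6}$ \cite{dhar83}. Taking this as input,
the implication from (c) to (a) shows that $N(r)$ is asymptotic to a constant
times $r^{5/6}$. No assumption about transfer-matrix eigenvalues at complex
activity is needed. For hard squares, which are unsolved, Theorem 1 accounts
asymptotically for the end of the real segment seen in \cite{assis}, and
Theorem 3 gives $\sigma\ge-1/3$.

\section{Continuum Gases and Branched Polymers}

The invariant cone is closed under integration as well as addition. This
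lets us treat continuum gases. A different recursion for such gases has been
used by Michelen and Perkins at positive activity \cite{michelen}.

\subsection{Repulsive Gases with a Hard Core}

Consider an even measurable pair potential $V\ge0$ on $\mathbb R^D$, in units
of $k_BT$, which is infinite for $|p|<a_0$ and zero for $|p|>a_1$, where
$0<a_0\le a_1$. Let $\sum b_nz^n$ be the Mayer series of the pressure, $x_c$
its radius of convergence, and $\rho(x)=\sum n|b_n|x^n$. Define $N$ and
$\Phi$ as before, counting zeros per unit volume.

\claim{Theorem 4}{There is an increasing function $\omega$ satisfying
(\ref{omega}) for which Theorem 1 holds in every bounded measurable region.
Equation (\ref{laplace}) and the equivalences in Theorem 2 hold with
$(1-x_c)\lambda^{-n}A_n$ replaced by $n|b_n|x_c^n$, and $\kappa$ by $1/x_c$.}

For a measurable profile $0\le f\le1$ of bounded support, let $Z_f$ be the
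partition function with activity $-xf(p)$. It is a polynomial in $x$. The
sign property \cite{groeneveld} now reads
\be
-\log Z_f=\sum_nx^n\int c_n(p_1,\dots,p_n)\prod_if(p_i)\,dp_i,\qquad c_n\ge0,
\ee
with translation-invariant $c_n$, and $0<x_c<\infty$. For $0<x<x_c$, the
series converges, and $Z_f$ is positive and decreasing in $f$.

Divide space into cubic cells, so small that the block of $3^D$ cells around
any cell has diameter less than $a_0$. Call $(f,f')$ a boundary pair at the
cell $Q$ if $f'\le f$, the two agree outside $Q$, and $f$ vanishes on some
cell $Q_0$ within distance $a_1$ of $Q$. Put $e_p(p')=e^{-V(p-p')}$ and
$Y=Z_{f'}/Z_f$. Since $Q$ holds at most one particle,
\be
\frac1Y=1-\int_Q[f(p)-f'(p)]\,R_p\,dp,\qquad
R_p=\frac{xZ_{f'e_p}}{Z_{f'}}. \label{crec}
\ee
We can pass from $f'$ to $f'e_p$ by first emptying $Q$, and then changing the
other cells one at a time. This writes $R_p/x$ as a product of ratios $Y$ for
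boundary pairs, as in (\ref{rec}).

The induction is on the number of cells on which $f$ is not identically zero.
For a given number, we first treat the pairs with $f'=0$ on $Q$. For these,
the first factor of the product is absent and the others involve fewer cells.
The remaining pairs then involve only ratios already treated.

We next need the analogue of (\ref{small}). Let $f$ vanish on a cell $Q$, and
let $\tilde f$ be $f$ with the whole block around $Q$ emptied. For $p\in Q$
we have $fe_p\le\tilde f$. So, for $0<x<x_c$,
\be
0<Z_{f+1_Q}=Z_f-x\int_QZ_{fe_p}\,dp\le Z_f-x|Q|\,Z_{\tilde f}. \label{block}
\ee
Let $U$ be a cube made of $m$ cells, centred at $Q_0$. We take it large
enough to contain the $a_1$-neighbourhood of every cell within distance $a_1$
of $Q_0$. If $f$ vanishes on $Q_0$, using (\ref{block}) $m$ times, outwards
from $Q_0$, gives $Z_{f1_{U^c}}/Z_f\le(x|Q|)^{-m}$.

Let $I_n$ be the integral of $c_n$ over configurations with no point in $Q_0$
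and some point in $U$. Letting $f$ increase to $1_{Q_0^c}$ and $x$ to $x_c$,
we find $\sum I_nx_c^n<\infty$. So
\be
\omega(t)=t+\sum_nI_nx_c^n(1-e^{-nt})
\ee
satisfies (\ref{omega}). For a boundary pair, the $n$-th coefficients of
$\log Y$ and $\log(R_p/x)$ lie between $0$ and $I_n$. Hence $Z_f(x_c)>0$ for
every profile, and the last two bounds of (\ref{small}) hold for $R_p$ and
$Y$.

Writing $R_p(x)=R_p(x_c)e^{-t-z_p}$, equation (\ref{crec}) replaces
(\ref{step2}) by
\be
z=L\Big(\int_Qa(p)\,E(t+z_p)\,dp\Big),\qquad
a(p)=Y(x_c)\,[f(p)-f'(p)]\,R_p(x_c)\ge0.
\ee
As ${\cal K}$ is a closed convex cone, the induction of Sec.~II\,C now proves
(\ref{cusp}).

In place of Lemma 2, we need a zero-free neighbourhood of each point
$x_ce^{-i\vartheta}$ with $0<\vartheta<2\pi$. We use the same induction with
${\cal K}$ replaced by the closed sector
$\Sigma=\{|\arg z|\le\pi/2-\beta\}$, and with no real comparison point. This
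sector is preserved by $L(z)=\int_0^1(1/z+u)^{-1}du$. It remains to check
that $E(t+z)\in\Sigma$ for $z\in\Sigma$.

Since $\re E(i\vartheta)>0$, there is an $h>0$ such that $E$ maps the disc of
radius $2h$ about $i\vartheta$ into $\Sigma$, for all small $\beta>0$. Choose
$\beta$ so small that also $-\log\cos\beta\le(h/2)\sin\beta$, and let
$|t-i\vartheta|\le(h/2)\sin\beta$. If $|z|\le h$, then $t+z$ lies in the
disc. If $|z|>h$, then $\re(t+z)\ge(h/2)\sin\beta$, so
$|e^{-t-z}|\le\cos\beta$, and again $E(t+z)\in\Sigma$.

Finally, $\nu$ has finite mass because of the hard core, and
$n|b_n|=\int\zeta^{-n}d\nu$. Near the edge,
$x_c/\zeta=\exp(-(r/x_c)[1+O(\omega(r))])$. The arguments of Secs.~III\,A and
III\,B now apply, with no change of variable from $x$ to $y$. This proves
Theorem 4.

\subsection{Relation to Branched Polymers}

Brydges and Imbrie \cite{brydges} proved that the configuration volume of
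branched polymers made of $n$ hard spheres of unit diameter in $D+2$
dimensions, modulo translations and relabelling, is $(2\pi)^{n-1}|b_n|$. Here
$b_n$ refers to hard spheres in $D$ dimensions. Define the exponent
$\theta_{BP}$ from this sequence as $\theta$ was defined from $A_n$. Then
Theorem 4 gives
\be
\theta_{BP}(D+2)=\sigma(D)+2,
\ee
with $\sigma(D)$ the exponent of the actual distribution of zeros of the
hard-sphere gas. This is the relation of Parisi and Sourlas \cite{parisi}.
The identity of \cite{brydges} gives it in terms of the singularity of the
pressure, and Theorem 4 supplies the step from the pressure to the zeros.

Some questions remain open. We have shown that (a), (b) and (c) are
equivalent, but not that they hold on every lattice. Nor have we shown that
the common exponent depends only on the dimension, or that it equals the
exponent of the Ising ferromagnet. It would also be interesting to know
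whether, on Euclidean lattices, the limiting measure $\nu$ is exactly real
near the edge.

\end{document}
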